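# Igusa stacks and the Eichler–Shimura relation for all Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the Igusa stack and its minimal compactification for every Shimura datum and every prime $p$. This proves Scholze's fibre product formula for all Shimura varieties, including those of types $E_6$ and $E_7$. We deduce the congruence relation of Blasius and Rogawski at every hyperspecial prime, and compatibility with Fargues–Scholze parameters at every level. The proof uses neither abelian varieties nor integral canonical models.

## 1. Introduction

Let $(\mathbf G,\mathbf X)$ be a Shimura datum with Hodge cocharacter $\mu$. Fix a prime $p$, put $G=\mathbf G_{\mathbb Q_p}$, and let $E$ be the completion of the reflex field at a place above $p$. For neat $K$, let $X_K$ be the Shimura variety over $E$, of dimension $d$, and let $X_K^*$ be its minimal compactification. Put
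$$Y=\varprojlim_K X_K^\diamond,\qquad Y^*=\varprojlim_K X_K^{*\diamond}.$$
There is a Hodge–Tate period map $\pi:Y\to\mathrm{Fl}$ to a flag variety. The Beauville–Laszlo map $\mathrm{BL}:\mathrm{Fl}\to\mathrm{Bun}_G$ has open image $B$.

### Previous results

Blasius and Rogawski [BR] conjectured that Frobenius satisfies the Hecke polynomial on the cohomology of $X_K$. Wu [Wu1] proved this for Hodge type, by proving the $S=T$ conjecture of Xiao and Zhu [XZ]. See also [Lee], and [Wu2] for intersection cohomology.

The relation is now understood as a consequence of Scholze's conjecture [Zh, Conj. 1.1] that $\pi$ is the pullback of an *Igusa stack* over $B$. Igusa stacks have been constructed:

- for PEL type, by Zhang [Zh];
- for Hodge type, by Daniels, van Hoften, Kim and Zhang [DHKZ1] and by Kim [Kim];
- for abelian type, in [DHKZ2];
- for meta-unitary Shimura varieties, in [Pa].

Intersection complexes on Igusa stacks are studied in [IC], and basic uniformization for abelian type in [Un].

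These constructions all rest on abelian varieties. For general Shimura varieties, even integral canonical models are known only at sufficiently large primes [BST, MY].

### New results

**Theorem A.** *Let $(\mathbf G,\mathbf X)$ be any Shimura datum and $p$ any prime. Then $\pi$ extends to $Y^*$. There is a v-stack $\mathrm{Igs}^*$, proper over $B$, with an action of $\mathbf G(\mathbb A_f^p)$ and an open substack $\mathrm{Igs}$, such that*
$$Y^*=\mathrm{Igs}^*\times_B\mathrm{Fl},\qquad Y=\mathrm{Igs}\times_B\mathrm{Fl}.$$
*These identifications are $\mathbf G(\mathbb A_f)$-equivariant. They identify the absolute Frobenius $\varphi$ of $Y^*$ with $\mathrm{id}\times\varphi$.*

Let $\mathbf G^c=\mathbf G/Z_s$, where $Z_s$ is the smallest central torus such that the centre of the quotient has equal $\mathbb Q$-rank and $\mathbb R$-rank. Fix $\ell\ne p$, a neat $K^p$, and an algebraic $\overline{\mathbb Q}_\ell$-representation $\xi$ of $\mathbf G^c$. Let $H_K$ be any one of
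$$H^i(X_{K,\bar E},\mathcal L_\xi),\qquad H^i_c(X_{K,\bar E},\mathcal L_\xi),\qquad IH^i(X^*_{K,\bar E},\mathcal L_\xi),$$
and put $H=\varinjlim_{K_p}H_{K^pK_p}$.

We normalize canonical models as in [Mi], and match uniformizers with geometric Frobenius elements. For an irreducible smooth representation $\sigma$ of $G(\mathbb Q_p)$ with Fargues–Scholze parameter $\phi_\sigma$, put
$$r_\sigma=(r_{-\mu}\circ\phi_\sigma|_{W_E})\otimes|\cdot|^{-d/2}.$$
For $x\in\overline{\mathbb Q}_\ell[W_E]$, let $\chi_x(t)$ be the polynomial over the Bernstein centre whose value at $\sigma$ is $\det(t-r_\sigma(x))$.

**Theorem B.** *For every Shimura datum and every $p$:*

1. *$\chi_x(x)=0$ on $H$.*
2. *If $\sigma\boxtimes R$ is an irreducible $G(\mathbb Q_p)\times W_E$-subquotient of $H$, then $R$ is a constituent of $r_\sigma$.*
3. *If $K_p$ is hyperspecial, every geometric Frobenius element of $W_E$ satisfies the Hecke polynomial on $H_K$, and inertia acts unipotently.*

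Let $b$ be the basic class in $B$. Put $J=J_b(\mathbb Q_p)$, and let $M_{K_p}$ be the associated local Shimura variety.

**Corollary C.** *If $\mathbf G=\mathbf G^c$, the basic locus of $X_{K,\breve E}$ is a nonempty finite disjoint union of quotients $\Gamma_i\backslash M_{K_p}$, with $\Gamma_i\subset J$ discrete and cocompact.*

We do not treat the toroidal or integral versions of Scholze's conjecture, and we do not identify the groups $\Gamma_i$. For fixed $K$, the group $H_K$ is unramified at almost all $p$ by generic base change. At the remaining hyperspecial primes we prove only that inertia is unipotent.

### Method

Following Kim [Kim], we view an Igusa stack as a descent datum and pass from a larger Shimura datum to a subdatum. The larger datum is Piatetski-Shapiro's $\mathrm{Res}_{F/\mathbb Q}\mathbf G_F$. We choose $F$ so that the relevant non-basic Newton strata have codimension at least two. This has two consequences.

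First, the basic period domain contains many projective lines. This forces the basic locus of the Shimura variety to be uniformized (§5).

Second, a Hartogs theorem extends the descent datum from the basic locus to all of $Y^*$ (§4). It rests on theorems of Witaszek and Bhatt.

## 2. Preliminaries

### Notation

We use v-stacks over $\mathbb F_p$, as in [S17, FS], and usually omit $\diamond$. Products of rigid spaces, and products with $\mathbb P^m$, $\mathbb G_m$ or a polydisc, are over the evident base field. Other unadorned products are absolute. Put $k=\overline{\mathbb F}_p$. Let $D_r$ be the closed $d$-dimensional polydisc of radius $r$, viewed as an additive group. A superscript "bas" denotes the preimage of the open basic point of $B$.

Put $\Delta=G(\mathbb Q_p)\times\varphi^{\mathbb Z}$ and
$$\mathcal F=[\mathrm{Fl}/\Delta],\quad \mathcal Y=[Y/\Delta],\quad \mathcal Y^*=[Y^*/\Delta],\quad \mathrm{Div}_E=\operatorname{Spd}E/\varphi^{\mathbb Z}.$$
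Recall that $\operatorname{Spd}k\times\mathrm{Div}_E=[\operatorname{Spd}\mathbb C_p/W_E]$.

For a bundle $\mathcal E:S\to B$, the space $S\times_B[\mathrm{Fl}/G(\mathbb Q_p)]$ parametrizes the modifications of $\mathcal E$, of the relevant minuscule type, that are geometrically trivial. It is a partially proper open subset of a flag bundle over $S\times\operatorname{Spd}E$. Thus $\mathcal F\to B\times\mathrm{Div}_E\to B$ are cohomologically smooth v-covers.

Sheaves descend along v-covers. So Theorem A asks for a $\mathbf G(\mathbb A_f^p)$-equivariant descent datum on $\mathcal Y^*\to\mathcal F$ along $\mathcal F\to B$ that preserves $\mathcal Y$.

### Quoted results

Fix a smooth projective toroidal compactification $X_K^{\rm tor}$. Let $Y^{\rm tor}$ be the limit of its normalizations in the $X_{K'}$ for $K'\subset K$. The log canonical bundle $\omega$ is pulled back from an ample bundle on $X_K^*$ [Mu, Prop. 3.4].

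**(Q1)** [DLLZ, Thm. 1.2], [RC, §§2.2, 4]. The $G^c(\mathbb Q_p)$-local system $\mathbb L$ on the pro-Kummer-étale site of $X_K^{\rm tor}$ is de Rham. It is associated with the canonical extension of the standard principal bundle $\mathcal P$, with its flat connection and Hodge filtration. The lattice
$$\mathbb M_0=(\mathcal P\otimes\mathcal O\mathbb B^+_{\rm dR,log})^{\nabla=0}\subset\mathbb L\otimes\mathbb B_{\rm dR}$$
has reduction $\mathcal P\otimes\widehat{\mathcal O}$. Its position defines an extension $Y^{\rm tor}\to\mathrm{Fl}$ of $\pi$. Over $\mathbb C_p$, the anticanonical bundle of $\mathrm{Fl}$ pulls back to $\omega$.

**(Q2)** [Wi, Thm. 1.2]. A line bundle on a proper scheme over a complete discrete valuation ring of mixed characteristic is semiample if it is semiample on both fibres.

**(Q3)** [Bh, Thms. 1.1, 5.1]. Let $A$ be an excellent normal domain with absolute integral closure $A^+$. Then $H^i_x((A^+/p)_x)=0$ for $x\in\operatorname{Spec}A/p$ and $i<\dim(A/p)_x$.

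**(Q4)** [Sen]. Let $L$ be finite over $\breve{\mathbb Q}_p$. A $\mathbb Q_p$-representation of $\mathrm{Gal}_L$ whose tensor product with $\mathbb C_p$ is trivial has finite image.

**(Q5)** [KS, Prop. 4.1]. Let $S$ be a regular, pure-dimensional, excellent scheme. A finite étale cover of a dense open subset extends to $S$ if it extends over the normalization of every curve meeting that subset.

### Five lemmas

Let $C/\mathbb C_p$ be complete and algebraically closed. For a rank-one point $x$ of a locally spatial diamond over $C$, let $C(x)$ be its geometric field. Let $\delta(x)$ be the transcendence degree of the residue field extension of $C(x)/C$. A subset $Z$ of a rigid space has *dimension at most $e$* if $\delta\le e$ on $Z_C$ for every $C$.

**Lemma 2.1** (compare [CS, §4.2]). *Consider a $d$-dimensional flag variety of minuscule modifications of a basic bundle $\mathcal E_0$. The locus where the modification is isomorphic to $\mathcal E_{b'}$ has dimension at most $d-\langle2\rho,\nu_{b'}\rangle$.*

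*Proof.* Let $M$ parametrize points of this locus together with an isomorphism to $\mathcal E_{b'}$. It is a torsor under the locally profinite group $\operatorname{Aut}\mathcal E_0$ over an open subset of the flag variety of $\mathcal E_{b'}$. So $\delta\le d$ on $M$.

The fibre of $M$ over a geometric point $x$ is $(\operatorname{Aut}\mathcal E_{b'})_{C(x)}$. Its identity component is an iterated extension of spaces $H^0(\mathcal O(a/h))$ with $a>0$ and $\sum a=\langle2\rho,\nu_{b'}\rangle$ [FS, III.5.1]. An injection $\mathcal O^h\to\mathcal O(a/h)$ exhibits $H^0(\mathcal O(a/h))/\mathbb Q_p^h$ as an iterated extension of $a$ affine lines. Since $\delta$ is additive in fibrations, $M$ has a point with $\delta=\delta(x)+\langle2\rho,\nu_{b'}\rangle$. ∎

We use the following topological fact twice: a continuous map to a profinite set descends along an open surjection with connected fibres.

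**Lemma 2.2.** *Let $V$ be smooth of pure dimension $d$ over $\mathbb C_p$. Let $Z\subset V$ be closed, generalizing, and of dimension less than $d$. Then every locally constant function $u:V\setminus Z\to\{0,1\}$ extends uniquely to $V$.*

*Proof.* First, the complement of such a subset in a polydisc over any $C$ is nonempty and connected. Indeed, enlarge $C$ so that its value group is $\mathbb R_{>0}$ and a given point $w$ of the complement is classical. The Gauss points of the polydiscs centred at $w$ have $\delta=d$. They form a path from $w$ to the Gauss point of the whole polydisc.

The extension is unique because $V\setminus Z$ is dense. So we may assume that $V$ is affinoid with étale coordinates. For small $r$, the group $D_r$ acts on $V$ by translation. The map $\{(v,a):av\notin Z\}\to V$ is open and surjective with connected geometric fibres. Hence $(v,a)\mapsto u(av)$ descends to $V$. ∎

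A *profinite family* over $S$ is a map that is v-locally of the form $\Sigma\times S\to S$, with $\Sigma$ profinite.

**Lemma 2.3.** *Let $S'\to S$ be a universally open v-cover with connected geometric fibres. Pullback of profinite families is fully faithful. Hence a profinite family on $S'$ descends to $S$ if it does so v-locally on $S$.*

*Proof.* Locally, a morphism is a continuous map $|\Sigma\times S|\to\Sigma'$. Apply the topological fact. ∎

**Lemma 2.4.** *Let $T\subset G$ be a maximal torus, and let $\mu_T$ be a cocharacter of $T$ conjugate to $\mu$, with field of definition $E'$. There is a map $\psi:\operatorname{Spd}k\times\mathrm{Div}_{E'}\to\mathcal Y$ over $\mathrm{Div}_E$ whose composite to $B$ is the constant bundle attached to a class in $B(T)$.*

*Proof.* We adapt [De, 5.1]. Consider pairs consisting of a regular semisimple $v\in\operatorname{Lie}\mathbf G$ and a conjugate of $\mu$ commuting with $v$. They form a geometrically irreducible variety over the reflex field, finite étale over the space of $v$.

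By Hilbert irreducibility with weak approximation, there is a rational $v$ with irreducible fibre whose centralizer $\mathbf T$ has two further properties. It is $G(\mathbb Q_p)$-conjugate to $T$, and some $h\in\mathbf X$ factors through $\mathbf T_{\mathbb R}$. We may assume $\mathbf T_{\mathbb Q_p}=T$. By irreducibility, some embedding $\overline{\mathbb Q}\to\bar E$ over the reflex field takes $\mu_h$ to $\mu_T$.

We obtain a special point $y\in Y(\mathbb C_p)$. By the definition of canonical models, $W_{E'}$ acts on $y$ through the reflex norm $W_{E'}\to E'^\times\to T(\mathbb Q_p)$. So $y$ descends to a map $\psi:[\operatorname{Spd}\mathbb C_p/W_{E'}]\to\mathcal Y$.

The resulting $T(\mathbb Q_p)$-torsor is a pushout of the Lubin–Tate torsor, whose modification is the constant line bundle $\mathcal O(\pm1)$ [FS, II.2]. This gives the last assertion. It is the calculation that constructs Igusa stacks for tori in [DHKZ2]. ∎

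**Lemma 2.5.** *Give $\operatorname{Spd}\mathbb C_p\times\mathrm{Div}_{E'}$ the untilt from its first factor. Then every function on it is constant.*

*Proof.* This space is connected. Let $B_I$ be the Fargues–Fontaine ring of $\mathbb C_p^\flat$ for a large compact interval $I$. Functions inject into $(B_I\widehat\otimes_{\mathbb Q_p}\mathbb C_p)^{\mathrm{Gal}_{E'}}$, where the group acts only on $B_I$. Since $B_I\subset B_{\rm dR}^+$, these invariants lie in $E'\otimes_{\mathbb Q_p}\mathbb C_p$. Every function is therefore algebraic over $\mathbb C_p$, hence constant. ∎

## 3. The period map on the minimal compactification

Let $\mathrm{red}:|\mathbb P^N_{\mathbb C_p}|\to|\mathbb P^N_k|$ be the specialization map of the adic projective space. Part (c) below plays the role of Scholze's fake Hasse invariants.

**Proposition 3.1.**

(a) *The period map extends to a proper $\mathbf G(\mathbb A_f)$-equivariant map $\pi:Y^*\to\mathrm{Fl}$.*

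(b) *$(Y^*)^{\rm bas}\subset Y$.*

(c) *Let $U_1,\dots,U_n$ be quasicompact open subsets of $P=(\mathrm{Fl}\times\mathbb P^m)_{\mathbb C_p}$. There are a level $K$, a finite extension $E_1/E$, and finite maps*
$$s:P\to\mathbb P^N,\qquad f:X^*_{K,E_1}\times\mathbb P^m\to\mathbb P^N$$
*with the following properties. Each $U_i$ is the preimage of an open set under $\mathrm{red}\circ s$. Moreover $\mathrm{red}\circ f=\mathrm{red}\circ s\circ(\pi\times\mathrm{id})$ on $Y^*_{\mathbb C_p}\times\mathbb P^m$.*

(d) *$\mathrm{Fl}_{\mathbb C_p}$ is covered by partially proper opens $O$ such that, for all small $K$, the space $\pi^{-1}(O)$ maps into an affine open subscheme of $X^*_{K,\mathbb C_p}$.*

*Proof.* (a) The map $Y^{\rm tor}\to Y^*$ is a v-cover. Its geometric fibres are limits of connected projective varieties on which $\omega$ is trivial. On such a variety over $C$, the module $H^0(\mathcal O^+/p^n)$ is almost $\mathcal O_C/p^n$ [S13b, Thm. 3.17]. So functions on each fibre are constant.

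By (Q1), the anticanonical coordinates of the period map are functions on the fibre. The period map therefore descends to $Y^*$. It is proper because $Y^*$ is proper, and equivariant because $Y$ is dense.

(b) At a geometric boundary point of $Y^{\rm tor}$, the monodromy around a boundary divisor is a nontrivial unipotent element $u\in G^c(\mathbb Q_p)$. It preserves $\mathbb M_0$. It acts trivially on the reduction of $\mathbb M_0$, since $\mathcal P$ is a bundle on $X_K^{\rm tor}$. So $u$ is a nontrivial automorphism of the modified bundle that is trivial on one fibre. The automorphism group of a basic bundle acts faithfully on each fibre, so the point is not basic.

(c) By Raynaud's theory of formal models, we can choose sections $s_0,\dots,s_N$ of a power of $\omega_{\rm Fl}^{-1}\boxtimes\mathcal O(1)$, defined over $\bar E$ and without common zero, such that each given open is a union of sets $\{|s_j|\le|s_i|\text{ for all }j\}$. View them as sections of the corresponding power $\omega_1$ of $\omega\boxtimes\mathcal O(1)$ on $Y^{\rm tor}_{\mathbb C_p}\times\mathbb P^m$.

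By Ax–Sen–Tate, the value of a function at a rank-one point of this space lies in the completed union of the finite-level residue fields. So the $s_i$ can be approximated by finite-level sections near the closure of that point. By quasicompactness, there are a finite affinoid cover $(V_a)$ of some $X^{\rm tor}_{K,E_1}\times\mathbb P^m$ and sections $s_{i,a}\in\omega_1(V_a)$ with
$$|s_{i,a}-s_i|\le|p|\max_j|s_j|\quad\text{over }V_a.$$

Choose a normal projective $\mathcal O_{E_1}$-model $\mathfrak X$ in which all the sets $\{|s_{j,a}|\le|s_{i,a}|\text{ for all }j\}$ come from open subschemes. The $s_{i,a}$ generate a line bundle $\mathcal N$ on the formal completion of $\mathfrak X$, hence on $\mathfrak X$. Its generic fibre is $\omega_1$. Their reductions glue to sections $\bar s_i$ generating $\mathcal N/p$. By (Q2), $\mathcal N$ is semiample.

Let $\mathfrak X\to\mathfrak X^*$ be the associated contraction. The generic fibre of $\mathfrak X^*$ is $X^*_{K,E_1}\times\mathbb P^m$. The contraction has connected fibres, so a power of each $\bar s_i$ descends to the reduced special fibre of $\mathfrak X^*$. By Serre vanishing, a further power lifts to $\mathfrak X^*$.

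We obtain $e\ge1$ and sections $f_i$ of the ample bundle $\omega_1^e$ with $|f_i-s_i^e|<\max_j|s_j|^e$ everywhere. Take $f=(f_i)$ and $s=(s_i^e)$.

(d) Take $m=0$ in (c), and let $O_i$ be the complement of $\pi(\{f_i=0\})$. These partially proper opens cover $\mathrm{Fl}_{\mathbb C_p}$, and $\{f_i\ne0\}$ is affine. ∎

**Lemma 3.2.** *The stabilizer in $\mathbf G(\mathbb A_f^p)$ of a geometric point $y$ of $Y^*$ determines the dimension of its Baily–Borel stratum.*

*Proof.* We may work over $\mathbb C$. Let $Q$ be the parabolic subgroup attached to the stratum, with $Q=\mathbf G$ for the interior. Up to conjugacy, the stabilizer of $y$ in $K$ is the closure of an arithmetic subgroup of the centralizer of the boundary component. This centralizer is normal in $Q$ and contains the unipotent radical $U_Q$.

The stabilizer of $y$ in $K_\ell$ is normal in that closure, and contains an open subgroup of $U_Q(\mathbb Q_\ell)$. By Borel density, its Zariski closure has unipotent radical $U_Q$. This determines the conjugacy class of $Q$, hence the dimension. ∎

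## 4. A Hartogs theorem

The space $\mathrm{Fl}\times_B\mathrm{Fl}$ carries two different untilts. We therefore need to extend functions with respect to an arbitrary untilt. For a map $\sharp:S\to\operatorname{Spd}\mathbb Q_p$, write $\mathcal O^\sharp$ for the corresponding structure sheaf on the v-site of $S$.

**Lemma 4.1.** *Let $V$ be a connected normal affinoid over a finite extension of $\mathbb Q_p$, and put $A=\mathcal O^\circ(V)$. Let $Z\subset\operatorname{Spec}A/p$ be closed of codimension at least $c$, and let $V'\subset V$ be the tube of its complement. Let $V_\infty=\varprojlim V_\alpha$, where each $V_\alpha$ is normal, finite over $V$, and has all components dominating $V$.*

*For any untilt $\sharp$ of $V_\infty$ and any $\mathcal O^\sharp$-vector bundle $\mathcal V$, the map*
$$\mathcal V(V_\infty)\to\mathcal V(V_\infty\times_VV')$$
*is injective if $c\ge1$ and bijective if $c\ge2$.*

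*Proof.* Let $V^+$ be the affinoid perfectoid space attached to the $p$-adic completion of $A^+$. Put
$$\Pi=\operatorname{Aut}(A^+/A),\qquad \Theta=\varprojlim\operatorname{Hom}_V(V^+,V_\alpha),\qquad S=V^+\times\Theta.$$
The map $S\to V_\infty$ is a v-cover, and $\Pi$ acts transitively on its geometric fibres. Both facts follow from finite level by compactness. Thus $\mathcal V(V_\infty)=\mathcal V(S)^\Pi$, and likewise over $V'$.

It suffices to treat $S$ and $S'=S\times_VV'$. Vector bundles on an affinoid perfectoid space are summands of free ones, so we may take $\mathcal V=\mathcal O^\sharp$.

Let $\varepsilon=p^{-n}$ and $\varpi=((p^\flat)^\varepsilon)^\sharp$. For large $n$, the element $\varpi$ divides $p$ in $\mathcal O^{\sharp+}(S)$. Tilting then gives
$$\mathcal O^{\sharp+}/\varpi\cong\mathcal O^+/p^\varepsilon,$$
where the right side uses the original untilt.

Let $\mathcal K$ be the fibre of $R\Gamma(S,\mathcal O^{\sharp+})\to R\Gamma(S',\mathcal O^{\sharp+})$. Cover the complement of $Z$ by principal affine opens. By almost acyclicity on their preimages, $\mathcal K/\varpi$ is almost isomorphic to
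$$C(\Theta,\mathbb Z)\otimes R\Gamma_Z(A^+/p^\varepsilon).$$

The ring $A$ is excellent, so (Q3) gives $R\Gamma_Z(A^+/p)\in D^{\ge c}$. The module $A^+/p$ is an iterated extension of copies of $A^+/p^\varepsilon$, so both have the same first nonzero degree of local cohomology. Hence $\mathcal K/\varpi$ is almost in $D^{\ge c}$. By dévissage and $\varpi$-completeness, so is $\mathcal K$. Now invert $\varpi$. ∎

Call a map $U'\to U$ of taut locally spatial diamonds *locally profinite étale* (lpe) if $U'$ is covered by partially proper opens, each a limit of finite étale covers of a partially proper open of $U$. Examples are partially proper étale maps and torsors under $G(\mathbb Q_p)$.

This class is stable under base change. It is also stable under composition, for two reasons. In a limit of finite étale covers, a partially proper neighbourhood of a rank-one point contains a clopen part of the preimage of such a neighbourhood of its image. And finite étale covers of a quasicompact limit descend to a finite stage [S17, 11.23].

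Call $U\to\mathrm{Fl}$ *good* if there are an lpe surjection $U'\to U$ and an lpe map $U'\to(\mathrm{Fl}\times\mathbb P^m)_{\mathbb C_p}$ over $\mathrm{Fl}$. Put $Y_U^*=Y^*\times_{\rm Fl}U$.

**Lemma 4.2.** *The spaces $\mathrm{Fl}\times_B\dots\times_B\mathrm{Fl}$ are good via the first projection.*

*Proof.* We show that $U\times_B\mathrm{Fl}$ is good if $U$ is. Extracting $p$-power roots of toric coordinates, we may assume that $U'$ is perfectoid.

The space $U'\times_B\mathrm{Fl}_{\mathbb C_p}$ is a $G(\mathbb Q_p)$-torsor over a partially proper open in a flag bundle over the perfectoid space $U'\times\operatorname{Spd}\mathbb C_p$. This bundle becomes trivial on a partially proper étale cover. So our space has an lpe cover that is lpe over the absolute product $U'\times F^\diamond$, where $F$ is a flag variety over $\mathbb C_p$.

Let $\widetilde{\mathbb G}_m$ be the sheaf $(R,R^+)\mapsto R^\times$. It contains $\operatorname{Spd}\mathbb Q_p^{\rm cyc}$ as a partially proper open. Extracting roots of coordinates shows that $F^\diamond$ has an lpe cover that is lpe over $\operatorname{Spd}\mathbb Q_p^{\rm cyc}\times\widetilde{\mathbb G}_m^{\,d}$. Finally, $U'\times\widetilde{\mathbb G}_m^{\,d+1}$ is a limit of finite étale covers of $U'\times\mathbb G_m^{d+1}$, formed with the untilt of $U'$. ∎

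Let $c\ge1$ be the minimum of $\langle2\rho,\nu_{b'}\rangle$ over the non-basic classes $b'$ in $B$, with $c=\infty$ if there are none.

**Proposition 4.3.** *Let $U$ be good, let $\sharp$ be any untilt of $U$, and let $\mathcal V$ be an $\mathcal O^\sharp$-vector bundle on $Y^*_U$. Restriction of sections to the basic locus is injective. It is bijective if $c\ge2$.*

*Proof.* By descent, we may assume that $U$ is a limit of finite étale covers of a quasicompact open $U_1\subset P=(\mathrm{Fl}\times\mathbb P^m)_{\mathbb C_p}$.

Let $U_2\subset U_1^{\rm bas}$ be any quasicompact open. Apply Proposition 3.1(c), and write $U_i=(\mathrm{red}\circ s)^{-1}(O_i)$. Let $Z_0\subset\mathbb P^N_k$ be the closure of the image of $P\setminus P^{\rm bas}$. It is disjoint from $O_2$.

That image is pro-constructible. So each point of $Z_0$ is a specialization of the image of a rank-one non-basic point. Lemma 2.1 gives $\dim Z_0\le d+m-c$. Put
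$$U_3=(\mathrm{red}\circ s)^{-1}(O_1\setminus Z_0),\qquad\text{so that}\quad U_2\subset U_3\subset U_1^{\rm bas}.$$

Let $O\subset O_1$ be a principal open in a standard chart. After enlarging $E_1$, the space $V=(\mathrm{red}\circ f)^{-1}(O)$ is a normal affinoid over $E_1$ of pure dimension $d+m$. Its reduction is finite over $O$, because $f$ is finite. So the preimage of $Z_0$ in the reduction has codimension at least $c$.

The part of $Y^*_U$ over $O$ is a limit of normal finite covers of $V$. Lemma 4.1 applies to each component of $V$. Gluing over $O$, we obtain the assertion for restriction to the preimage of $U_3$. The sets $U_3$ are cofinal among the quasicompact opens of $U_1^{\rm bas}$, so we may pass to the limit. ∎

**Corollary 4.4.** *Let $U$ be good and let $t:U\to\mathrm{Fl}$ be any map of diamonds. A map $\theta:(Y^*_U)^{\rm bas}\to Y^*$ with $\pi\theta=t$ has at most one extension to $Y^*_U$ with the same property. It has one if $c\ge2$.*

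*Proof.* Use the untilt defined by $t$. The equalizer of two maps to a projective variety is cut out by sections of a line bundle. So, by Proposition 4.3, two such maps agree if they agree on the basic locus. This proves uniqueness.

Existence is therefore lpe-local on $U$. We may assume that $t$ lifts to an open $O$ as in Proposition 3.1(d). At each small level, $\theta$ then maps to an affine scheme. It is given by a ring homomorphism to $\mathcal O^\sharp((Y^*_U)^{\rm bas})=\mathcal O^\sharp(Y_U^*)$. So it extends, compatibly in the level. The identity $\pi\theta=t$ extends by the first paragraph. ∎

## 5. The basic locus

Fix $K^p$ and put $Y_{K^p}=Y/K^p$. Let $\mathrm{Fl}^{\rm dR}$ be the flag variety of modifications of $\mathcal E_b$ over $\breve E$, and let $\mathcal A\subset\mathrm{Fl}^{\rm dR}$ be the admissible locus. It is geometrically connected by Lemmas 2.1 and 2.2.

Pull back $[Y_{K^p,\breve E}/G(\mathbb Q_p)]\to[\mathrm{Fl}_{\breve E}/G(\mathbb Q_p)]$ along $b:\operatorname{Spd}k\to B_k$. This gives a $J$-equivariant map
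$$N\to\mathcal A,$$
which is proper by Proposition 3.1(a),(b).

**Proposition 5.1.** *Over each quasicompact open of $\mathcal A$, the space $N$ is a limit of finite étale covers, and it surjects onto each of them. In particular, $N\to\mathcal A$ is universally open.*

*Proof.* **Step 1: reduction to $\mathbf G=\mathbf G^c$.** Let $K^c$ be the image of $K$ in $\mathbf G^c(\mathbb A_f)$. Let $A_1$ be an open subgroup of the profinite group $Z_s(\mathbb A_f)/\overline{Z_s(\mathbb Q)}$.

A small $K_p$ acts on $Y_{K^p}/A_1$ through $K_p^c$. So $Y_{K^p}/A_1\to Y^c_{K^{c,p}}$ is the pullback of the finite étale map $X_K/A_1\to X^c_{K^c}$. It is also $G(\mathbb Q_p)$-equivariant. Hence $N=\varprojlim N/A_1$, and each $N/A_1$ is finite étale over the analogous space for $\mathbf G^c$. We may therefore assume $\mathbf G=\mathbf G^c$.

**Step 2: setup.** Work over a finite extension $L/\breve E$ that splits $G$. Cover $\mathrm{Fl}^{\rm dR}$ by the unit polydiscs coming from big cells of its smooth model. Call these *charts*. The transition maps are isometries. So the disc of radius $r<1$ about a point does not depend on the chart.

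The map $M=M_{K_p}\to\mathcal A$ is étale and surjective. The space $N_M=N\times_{\mathcal A}M$ is the $J$-torsor over $X_K^{\rm bas}$ of isomorphisms of the modified bundle with $\mathcal E_b$. Such an isomorphism trivializes $\mathbb M_0$, hence $\mathcal P$.

This gives a $J$-equivariant closed immersion $N_M\to\mathcal P|_{X_K^{\rm bas}}$, compatible with the Hodge period map $\mathcal P\to\mathrm{Fl}^{\rm dR}$. The functor from connections to $\mathbb B_{\rm dR}^+$-local systems is fully faithful [S13a, Thm. 7.6]. Hence:

> **(H)** A map to $N_M$ from a smooth rigid space over a finite extension of $L$ is horizontal as a map to $\mathcal P$.

Let $\Omega\subset M$ be a quasicompact open mapping into a chart. Choose a torsion-free compact open $J_1\subset J$ preserving $\Omega$. Then $V=N_\Omega/J_1$ is a quasicompact rigid space, étale over $X_{K,L}$.

**Step 3: the torsor $N_\Omega\to V$ is trivial on discs.** At a classical point of $V$ with field $L'$, the torsor gives a homomorphism $\mathrm{Gal}_{L'}\to J_1$. Its pushout to $G(\mathbb C_p)$ comes from the fibre of $\mathcal P$, which is defined over $L'$. Apply (Q4) to a faithful representation of the inner form $J_b$. The homomorphism has finite image, so it is trivial.

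Now take a map from a closed unit polydisc over $L'$ to $V$. Each finite quotient of the pulled-back torsor splits at all classical points. By (Q5), it extends to a finite étale cover of $\operatorname{Spec}\mathcal O_{L'}\langle z_1,\dots,z_d\rangle$. This cover splits over the strictly henselian ring $\mathcal O_{L'}[[z_1,\dots,z_d]]$. So the torsor is trivial on the open unit polydisc.

**Step 4: horizontal translations preserve $N_\Omega$.** Choose a quasicompact open $Q\subset\mathcal P\times_{X_K}V$ that contains $N_\Omega$ and maps into the chart. By the Kodaira–Spencer isomorphism, the coordinate vector fields of the chart lift uniquely to horizontal vector fields on $Q$. These commute, since the connection is flat. For small $r$ they integrate to an action of $D_r$ on $Q$.

Let $x\in N_\Omega$ lie over a classical point of $V$. By Step 3, the orbit map $D_r\to Q\to V$ lifts on the open disc to a map to $N_\Omega$ through $x$. This lift is horizontal by (H), so it equals the orbit map to $Q$.

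Decrease $r$ once. The closed subset $\{(x,a):ax\in N_\Omega\}$ of $N_\Omega\times D_r$ now contains the fibres over all classical points of $V$. These are dense, because $N_\Omega\times D_r\to V$ is open. So $D_r$ acts on $N_\Omega$. For small $r$, this action covers the translation action on $\Omega$, since $\Omega$ is étale and separated over the chart.

For any $S\to\Omega$, the map $(x,s,a)\mapsto(ax,s)$ is an open immersion $N_S\times D_r\to N_\Omega\times_LS$. The target is a profinite torsor over $V\times_LS$, so it is open over $S$. Hence $N_\Omega\to\Omega$ is universally open.

**Step 5: an action along the fibres.** The horizontal vector fields project to a basis of the tangent bundle of $V$. By the inverse function theorem, $Q\times D_r\to Q\times V$ is an open immersion for small $r$. Pulling back, we find that
$$N_\Omega\times D_r\times J_1\to N_\Omega\times_LN_\Omega,\qquad(x,a,j)\mapsto(x,jax)$$
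is an open immersion.

Choose an open subgroup $J_2\subset J_1$ such that $jw\in D_rw$ for all $j\in J_2$ and $w\in\Omega$. For $x$ over $w$, put $j*x=jax$, where $aw=j^{-1}w$. Then
$$N_\Omega\times J_2\to N_\Omega\times_\Omega N_\Omega,\qquad(x,j)\mapsto(x,j*x)\tag{5.1}$$
is an open immersion. It is also closed, being proper.

Shrinking $J_2$ exhibits the diagonal of $N_\Omega\to\Omega$ as an intersection of clopen subsets. Thus $D_rx$ is the unique lift of the disc $D_rw$ through $x$. The group $J_2$ permutes these lifts, and $j*x$ is the point over $w$ on $j(D_rx)$.

This description shows that $*$ is a group action and does not depend on $\Omega$ or on the chart. Any quasicompact open $\Omega_0\subset\mathcal A$ is covered by the images of finitely many $\Omega$. So a small $J_2$ acts by $*$ on $N_{\Omega_0}$ over $\Omega_0$, and (5.1) remains a clopen immersion.

**Step 6: the quotients are finite étale.** The quotient $\bar N=N_{\Omega_0}/J_2$ for the action $*$ is proper and universally open over $\Omega_0$, with clopen diagonal.

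Its geometric fibres are finite discrete. Indeed, cover a fibre over $C$ by an affinoid perfectoid $S$. Then $S\times_{\bar N}S$ is clopen in $S\times_CS$. Since $\pi_0(S\times_CS)=\pi_0(S)^2$, it comes from a finite partition of $S$.

The space of $n$-tuples of distinct points of $\bar N$ over $\Omega_0$ has clopen image. So the cardinality of the fibres is locally constant. Where it equals $n$, that space is a v-cover which splits $\bar N$. Thus $\bar N$ is finite étale [S17, 10.11]. Finally, $N_{\Omega_0}$ is the limit of these quotients as $J_2$ shrinks. ∎

**Proposition 5.2.** *Suppose that $Z=\mathrm{Fl}^{\rm dR}\setminus\mathcal A$ has dimension at most $d-2$. Then $N_{\mathbb C_p}\cong\Sigma_{K^p}\times\mathcal A_{\mathbb C_p}$ for a profinite set $\Sigma_{K^p}$.*

*Proof.* Work over $\mathbb C_p$. Let $\lambda$ be a regular cocharacter of $G$. There are points $x_0,x_\infty$ and a dense Zariski open $F^\circ\subset\mathrm{Fl}^{\rm dR}$ such that $(x,t)\mapsto\lambda(t)x$ extends to
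$$e:F^\circ\times\mathbb P^1\to\mathrm{Fl}^{\rm dR},\qquad e(x,0)=x_0,\quad e(x,\infty)=x_\infty.$$
The $G$-orbit of $(x_0,x_\infty)$ is Zariski open in $(\mathrm{Fl}^{\rm dR})^2$. After conjugating $\lambda$, we may assume $x_0,x_\infty\in\mathcal A$.

Then $e^{-1}(Z)$ is isomorphic to an open subset of $Z\times\mathbb G_m$, so it has dimension at most $d-1$. Its projection to $F^\circ$ is closed. Let $O\subset\mathcal A$ be the complement of this projection in $F^\circ$. The complement of $O$ in $\mathrm{Fl}^{\rm dR}$ has dimension less than $d$, and $e(O\times\mathbb P^1)\subset\mathcal A$.

For affinoid $O'\subset O$, the space $e^*N$ is a limit of finite étale covers of $O'\times\mathbb P^1$, by Proposition 5.1. Each of these is canonically pulled back from $O'$, because $\mathbb P^1$ is simply connected. Comparing $t=0$ with $t=1$ gives $N_O\cong\Sigma_{K^p}\times O$, where $\Sigma_{K^p}$ is the fibre at $x_0$.

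Let $\Omega\subset\mathcal A$ be a connected affinoid. Each finite étale quotient of $N_\Omega$ splits over $\Omega\cap O$. Lemma 2.2, applied to the cover, shows that it splits over $\Omega$. So the trivialization extends uniquely to $\Omega$, and these extensions glue. ∎

## 6. Theorem A under a codimension hypothesis

In this section we assume:

> **(∗)** $G$ is quasi-split, and $\langle2\rho,\nu_{b'}\rangle\ge2$ for every non-basic $b'\in B(G)$ with $\kappa(b')\in\{0,\kappa(b)\}$.

Then $c\ge2$, and Proposition 5.2 applies by Lemma 2.1.

**Lemma 6.1.** *A $\mathbf G(\mathbb A_f)$-equivariant endomorphism of $Y^*_{\mathbb C_p}$ over $\mathbb C_p$ that fixes a point of $Y(\mathbb C_p)$ is the identity.*

*Proof.* It induces an endomorphism of the diamond of each $X^*_{K,\mathbb C_p}$. This is algebraic, by normality [SW, 10.2.3] and GAGA. It fixes a Hecke orbit, which is Zariski dense by real approximation. ∎

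**Step 1: descent to $B^{\rm bas}\times\mathrm{Div}_E$.** The pullback of $\mathcal F^{\rm bas}\to B^{\rm bas}\times\mathrm{Div}_E$ to the v-cover $\operatorname{Spd}\mathbb C_p$ is $\mathcal A_{\mathbb C_p}$. By Proposition 5.2 and Lemma 2.3, $\mathcal Y^{\rm bas}$ is the pullback of a profinite family $\mathcal S$ on $B^{\rm bas}\times\mathrm{Div}_E$.

Its fibre is $\Sigma=\varprojlim\Sigma_{K^p}$. This set has commuting actions of $J$, $W_E$ and $\mathbf G(\mathbb A_f^p)$.

**Step 2: an open subgroup of $W_E$ of finite index acts trivially on $\Sigma$.** An element $\tau\in W_E$ commutes with $J$. So it defines an automorphism of $\mathcal S$ over $B^{\rm bas}\times\operatorname{Spd}\mathbb C_p=[\operatorname{Spd}\mathbb C_p/J]$. Pulling back gives a $\mathbf G(\mathbb A_f)$-equivariant automorphism of $Y^{\rm bas}_{\mathbb C_p}$ over $\mathrm{Fl}_{\mathbb C_p}$. It extends equivariantly to $Y^*_{\mathbb C_p}$ by Corollary 4.4. By Lemma 6.1, if $\tau$ fixes one point of $\Sigma$, then it acts trivially.

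Apply Lemma 2.4 to an elliptic maximal torus $T$. Every class coming from $B(T)$ is basic. So $\psi$ gives a point of $\Sigma$ fixed by $W_{E'}$, and $W_{E'}$ acts trivially. Enlarge $E'$ so that it is Galois over $E$.

**Step 3: descent over $E'$.** Apply Lemma 2.3 to $B^{\rm bas}\times\mathrm{Div}_{E'}\to B^{\rm bas}$. By Step 2, $\mathcal Y^{\rm bas}_{E'}$ is pulled back from a profinite family on $B^{\rm bas}$. Its descent datum gives a map
$$\theta:(Y^*_{E'}\times_B\mathrm{Fl}_{E'})^{\rm bas}\to Y^*_{E'}$$
over the second projection. By Lemma 4.2 and Corollary 4.4, it extends to $Y^*_{E'}\times_B\mathrm{Fl}_{E'}$.

Uniqueness in Corollary 4.4 shows that the extension is equivariant for $\Delta\times\Delta$, for $\mathbf G(\mathbb A_f^p)$, and for the diagonal action of $\mathrm{Gal}(E'/E)$. Applied to the single and triple fibre products, it gives the unit and cocycle conditions. Therefore
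$$\mathcal Y^*_{E'}=\mathcal I\times_B\mathcal F_{E'}$$
for a v-stack $\mathcal I$ over $B$. Each $\gamma\in\mathrm{Gal}(E'/E)$ acts as $\alpha_\gamma\times\gamma$, where $\alpha_\gamma$ is an automorphism of $\mathcal I$ over $B$ commuting with $\mathbf G(\mathbb A_f^p)$.

**Step 4: $\alpha_\gamma=1$.** Let $T$ be a maximal torus in a Borel subgroup of $G$, and take $\mu_T$ dominant. Then $\mu_T$ is defined over $E$. Lemma 2.4 gives a class $b_T$ and, after base change to $E'$, a $\mathrm{Gal}(E'/E)$-equivariant map
$$\operatorname{Spd}\mathbb C_p\times\mathrm{Div}_{E'}\to\mathcal I\times_{B,b_T}\operatorname{Spd}\mathbb C_p.$$
The target is the fibre of $\pi$ through the special point $y$. By Proposition 3.1(d) and Lemma 2.5, the map is constant with value $y$. So $\alpha_\gamma\times\mathrm{id}$ fixes $y$, and Lemma 6.1 gives $\alpha_\gamma=1$.

Taking the quotient by $\mathrm{Gal}(E'/E)$ gives $\mathcal Y^*=\mathcal I\times_B\mathcal F$. The descent datum preserves $\mathcal Y$ by Lemma 3.2. This proves Theorem A under (∗). It also shows that all of $W_E$ acts trivially on $\Sigma$, so that $\mathcal I^{\rm bas}_k=[\Sigma/J]$.

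## 7. The general case

Let $F_0/\mathbb Q_p$ be a finite Galois extension splitting $G$. Choose a totally real field $F$ such that $F_p=F\otimes\mathbb Q_p$ is a field containing $F_0$, with $[F_p:F_0]$ divisible by $|\pi_1(G^{\rm ad})|$. Give $\mathbf G'=\mathrm{Res}_{F/\mathbb Q}\mathbf G_F$ the Shimura datum induced by the diagonal embedding. It has the same reflex field. We mark its objects with primes.

**Lemma 7.1.** *The datum for $\mathbf G'$ satisfies (∗).*

*Proof.* The group $G'$ is quasi-split. Shapiro's bijection $B(G'^{\rm ad})=B(G^{\rm ad}_{F_p})$ preserves $\langle2\rho,\nu\rangle$. The class of $\mu'$ in $\pi_1(G^{\rm ad})$ is a multiple of $[F_p:F_0]$, so it vanishes. It therefore suffices to consider a non-basic class with $\kappa=0$ in a split adjoint group.

Let $\nu$ be its dominant Newton point. Since $\kappa=0$, the point $\nu$ differs from an element of the coroot lattice by a rational combination of coroots of its centralizer. Choose a simple root $\alpha$ with $\langle\alpha,\nu\rangle>0$. The fundamental weight of $\alpha$ then takes a positive integer value on $\nu$. The other fundamental weights are nonnegative on $\nu$. Hence $\langle\rho,\nu\rangle\ge1$. ∎

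*Proof of Theorem A.* The map $g:Y^*\to Y'^*$ is a limit of finite maps and is compatible with the period maps. It satisfies $g^{-1}(Y')=Y$, and it restricts to a closed immersion $Y\to Y'$ [De, 1.15]. Basic classes map to basic classes.

By §6, the stack $\mathcal W=\mathrm{Igs}'^*\times_{B'}\mathcal F$ has a descent datum along $\mathcal F\to B$. We show that it induces one on $\mathcal Y^*$.

*The basic locus.* Let $\mathcal M$ be the fibre of $\mathcal F\to B$ over $b:\operatorname{Spd}k\to B$. It is connected. Over $\mathcal M$, the stack $\mathcal W$ becomes $\Sigma'\times\mathcal M$, and $\mathcal Y$ becomes a closed subsheaf $\mathcal Y_{\mathcal M}$.

The map $\mathcal Y_{\mathcal M}\to\mathcal M$ is closed, and it is open by Proposition 5.1. So, for clopen $\Sigma_1\subset\Sigma'$, the image of $\mathcal Y_{\mathcal M}\cap(\Sigma_1\times\mathcal M)$ is empty or all of $\mathcal M$. Hence $\mathcal Y_{\mathcal M}=\Sigma\times\mathcal M$ for a closed subset $\Sigma\subset\Sigma'$. Thus the descent datum preserves $\mathcal Y^{\rm bas}$.

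*The interior.* The descent datum gives a map $\theta':Y^*\times_B\mathrm{Fl}\to Y'^*$. Pull back by $\theta'$ the homogeneous equations of the image of $X^*_K$ in $X'^*_{K'}$. They vanish on the basic locus. So they vanish everywhere, by the injectivity in Proposition 4.3 for $\mathbf G$.

Thus $\theta'$ lands in $g(Y^*)$. The descent datum for $\mathbf G'$ preserves $Y'$, so $\theta'$ maps $Y\times_B\mathrm{Fl}$ into $Y$. This gives the descent datum on $\mathcal Y$.

*The boundary.* Let $j:Y\to Y^*$ be the inclusion. We claim that $j_*\mathbb F_\ell=\mathbb F_\ell$. Let $U_K$ be an affinoid étale over $X_K^*$, and consider a locally constant function on $U_K\times_{X_K^*}Y$. The largest normal subgroup of $K$ fixing this function on a fibre is open. It is locally constant on the interior of $U_K$, which has finitely many components. So the function comes from finite level, where it extends uniquely by normality. This proves the claim.

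By smooth base change [S17, 23.16], the same identity holds on $S=Y^*\times_B\mathcal F$. The map
$$g_S:S\times_{\mathcal W}\mathcal Y^*\to S,$$
formed using $\theta'$, is proper and quasi-pro-étale. Its sections correspond to algebra maps $g_{S*}\mathbb F_\ell\to\mathbb F_\ell$. Over a strictly totally disconnected base this is Stone duality, and the general case follows by descent.

The section over the interior gives an algebra map $g_{S*}\mathbb F_\ell\to j_*\mathbb F_\ell=\mathbb F_\ell$. It therefore extends to $S$. Equivariance and the cocycle condition follow because the interior is dense and $\mathcal Y^*\to\mathcal F$ is separated. ∎

*Proof of Corollary C.* We have shown that $X^{\rm bas}_{K,\breve E}=(\Sigma/K^p\times M_{K_p})/J$. This is nonempty by Lemma 2.4. The action $*$ of §5 is the action of $J_2$ on the first factor. It is free with finitely many orbits. So the compact set $\Sigma/K^p$ is a finite union of open $J$-orbits with discrete stabilizers. ∎

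## 8. Proof of Theorem B

We follow the method of [DHKZ1, §§8–9] and [Ko]. Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_\ell$ containing $\sqrt p$. After scaling, we may assume $x\in\mathcal O[W_E]$. Put $\Lambda=\mathcal O/\ell^e$.

**Sheaves on the Igusa stack.** Let $\mathcal I\to B_k$ be the descent of $Y^*_{K^p}=\varprojlim_{K_p}X^*_{K^pK_p}$. A $K^p$-stable lattice in $\xi$ gives a $\Lambda$-local system $\mathcal L$ on its interior. By Lemma 3.2, the union of the Baily–Borel strata of dimension at least $a$ descends to an open substack $\mathcal I_a$.

Let $j_a:\mathcal I_{a+1}\to\mathcal I_a$ and $j:\mathcal I_d\to\mathcal I$ be the inclusions. According to the cohomology theory, let $A$ be
$$Rj_*\mathcal L,\qquad j_!\mathcal L,\qquad\text{or}\qquad\tau_{\le d-1}Rj_{0*}\cdots\tau_{\le0}Rj_{d-1,*}\mathcal L.$$
Let $A_K$ be the complex on $X_K^*$ given by the same formula. Then
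$$H_K=\Big(\varprojlim_eH^i(X^*_{K,\bar E},A_K)\Big)\otimes_{\mathcal O}\overline{\mathbb Q}_\ell.$$
For intersection cohomology this is Deligne's formula. Here we use that, for constructible $\mathcal O$-complexes, truncation commutes with reduction modulo $\ell^e$ up to pro-isomorphism.

**Cohomology as a Hecke operator.** Take $K_p$ pro-$p$. The map $[Y^*_{K^p,\breve E}/K_p]\to\mathcal I$ is cohomologically smooth. So the pullback of $A$ is given by the same formula [S17, 23.16].

Pushforward from this stack to $X^*_{K,\breve E}$ is exact, because $K_p$ acts transitively on the geometric fibres of $Y^*_{K^p}\to X_K^*$. It therefore takes $A$ to the analytification of $A_K$; here we use [Hu, 3.8.1] to compare algebraic and analytic direct images.

Let $\mathscr F$ be the derived pushforward of $A$ to $B_k$, extended by zero to $\mathrm{Bun}_{G,k}$. Put $V=r_{-\mu}\otimes|\cdot|^{-d/2}$. The fibre of the minuscule Hecke correspondence over the trivial bundle is $\mathrm{Fl}/\varphi^{\mathbb Z}$. So Theorem A and base change [S17, 17.6] give
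$$\varinjlim_{K_p}R\Gamma(X^*_{K,\bar E},A_K)=R\Gamma(\mathrm{Fl}_{\mathbb C_p},\mathrm{BL}^*\mathscr F)=i_1^*T_V(\mathscr F)[-d].\tag{8.1}$$
Here $T_V$ is the Hecke operator of [FS, IX.2], and $i_1$ is the inclusion of the trivial stratum.

As in [DHKZ1, §8.4], this identification is $G(\mathbb Q_p)\times W_E$-equivariant. The equivariance for $W_E$ uses the Frobenius assertion of Theorem A. The sign of $\mu$ is independent of the group and can be read off from split tori. There, geometric Frobenius acts on points by $\mu(p)$, hence on functions by its inverse.

**Cayley–Hamilton.** We use V. Lafforgue's argument [La, Prop. 7.1]. Let $n=\dim V$. On $T_V(\mathscr F)$, compose the following operations:

1. the creation map $V\to V\otimes(V\otimes V^\vee)^{\otimes n}$;
2. the action of $x$ on each of the $n$ new copies of $V$;
3. the antisymmetrizer of all $n+1$ copies of $V$;
4. the $n$ annihilation maps.

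The composite is zero, since $\bigwedge^{n+1}V=0$. Expand the antisymmetrizer into permutations and each permutation into cycles. A cycle of length $m+1$ through the original copy of $V$ contributes $x^m$. Any other cycle, of length $m$, contributes the excursion operator $\operatorname{tr}(x^m\mid V)$. By Newton's identities, the sum is $\pm n!\,\chi_x(x)$.

Excursion operators act on (8.1) through elements of the Bernstein centre over $\mathcal O$ that do not depend on $e$. Their values on irreducible representations define $\phi_\sigma$ [FS, IX.4–IX.5]. Passing to the limit over $e$ at fixed $K_p$ and inverting $\ell$ proves (1).

For (2), suppose that $R$ is not a constituent of $r_\sigma$. By Jacobson density, some $x$ acts as $1$ on $R$ and as $0$ on the semisimplification of $r_\sigma$. Then $\chi_x(x)$ acts as $1$ on $\sigma\boxtimes R$, contradicting (1).

For (3), the Bernstein centre acts on $H_K=H^{K_p}$ through the spherical Hecke algebra, which is reduced. For spherical $\sigma$, the parameter $\phi_\sigma$ is the unramified Satake parameter, by compatibility with tori and parabolic induction [FS, I.9.6]. So excursion operators act as the corresponding Hecke operators; this is the form that $S=T$ takes here. If $\Phi$ is a geometric Frobenius element, $\chi_\Phi$ becomes the Hecke polynomial. If $\tau$ lies in inertia, $\chi_\tau$ becomes $(t-1)^n$. Now apply (1). ∎
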